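\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\B}{\mathbf B}
\newcommand{\la}{\lambda}
\newcommand{\spn}{\operatorname{span}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[The span and the orbits of an $\RR^n$-action]
{On the span of a manifold and the minimal dimension of the orbits of an $\RR^n$-action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\RR^n$, or any connected nilpotent Lie group, act smoothly on a connected manifold $M$.
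If $M$ is compact, or is the interior of a compact manifold with boundary, we show that some
orbit has dimension at most the span of $M$. This bound is optimal. For arbitrary $M$ it holds
with the span increased by one. In particular, in every dimension, the action has a fixed point
if $M$ is compact with non-zero Euler characteristic. We also prove the local form of this
statement, in terms of the Poincar\'e--Hopf index, for commuting vector fields.
\end{abstract}
\maketitle

{\em 2020 Mathematics Subject Classification:} Primary 37C85; Secondary 57R25.

\section{Introduction}\label{sec-1}

Manifolds, actions and vector fields are of class $C^\infty$. Manifolds are second countable
and, unless we say otherwise, have no boundary.

Lima \cite{LI} proved in 1964 that every action of $\RR^n$ on a compact surface of non-zero
Euler characteristic has a fixed point, and Plante \cite{PL} extended this to connected
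nilpotent groups. Two kinds of results are known in higher dimension.

The first kind bounds the dimension of the smallest orbit. The {\em span} of $M$ is the largest
number of everywhere independent vector fields on $M$. Its {\em rank} is the largest number of
such fields that also commute. Let $M$ be connected, of dimension $m$ and rank $k<m$. Then
every action of $\RR^n$ on $M$ has an orbit of dimension $<(m+k)/2$. This was proved by Molino
and Turiel \cite{MT} for compact $M$ and by Turiel \cite{TU} in general; the non-strict
inequality is due to Simen (see \cite[Proposition 4.2]{TU}). Even for $k=0$, this bound gives
no fixed point once $m\ge4$.

The second kind gives common zeros in low dimension. Bonatti \cite{BO} treated two commuting
{\em analytic} vector fields in dimension $\le4$, and Hirsch \cite{HI} any number of them in
dimension three. Without analyticity, the statement in dimension three is a conjecture, proved
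under additional hypotheses by Bonatti and Santiago \cite{BS} and by Alvarez, Bonatti and
Santiago \cite{ABS}.

We remove the term $m/2$ from the bound. Say that $M$ is of {\em finite type} if it is the
interior of a compact manifold with possibly empty boundary.

\begin{theorem}\label{T11}
Let $\RR^n$, or more generally a connected nilpotent Lie group, act on a connected manifold $M$.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $M$ is of finite type, for instance compact, some orbit has dimension $\le\spn M$.
\item For arbitrary $M$, some orbit has dimension $\le\spn M+1$.
\end{enumerate}
\end{theorem}

The bound in (a) is attained for every dimension and every span (Example \ref{E51}). It comes
from an approximation theorem. An {\em infinitesimal action} of a Lie algebra $V$ on $M$ is a
homomorphism $v\mapsto X_v$ into the vector fields of $M$, which need not be complete. We write
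$V(x)=\{X_v(x)\colon v\in V\}$.

\begin{theorem}\label{T12}
Consider an infinitesimal action on $M$ of a finite-dimensional nilpotent Lie algebra $V$ such
that $\dim V(x)\ge s\ge1$ for all $x\in M$. Let $v_1,\dots,v_s$ be any elements of the centre
of $V$, possibly zero, and let $K\subset M$ be compact. Then $X_{v_1},\dots,X_{v_s}$ can be
approximated, uniformly on $K$, by vector fields that are linearly independent at every point
of $K$.
\end{theorem}

The case $s=1$ extends the theorems of Lima and Plante to all dimensions. It also proves the
conjecture of \cite{BS,ABS} for $C^\infty$ fields, in any dimension and for any number of fields.
(The conjecture is stated there in class $C^1$, which our method does not reach.)

\begin{corollary}\label{C13}
\begin{enumerate}[label={\rm(\alph*)}]
\item Every action of a connected nilpotent Lie group on a compact connected manifold of
non-zero Euler characteristic has a fixed point.
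\item Let $\mathcal X$ be a set of pairwise commuting vector fields on $M$ and let $U\subset M$
be open and relatively compact. Suppose that some $X\in\mathcal X$ has no zero on $\partial U$
and has non-zero Poincar\'e--Hopf index in $U$. Then the elements of $\mathcal X$ have a common
zero in $U$.
\end{enumerate}
\end{corollary}

In terms of the rank, Theorem \ref{T11}(a) replaces ``$<(m+k)/2$'' by ``$\le k$'' whenever rank
and span agree. This covers compact manifolds of rank $0$ and open manifolds of finite type and
rank $\le2$ (Corollary \ref{C62}). We do not prove the bound $\le k$ for every manifold, and
when the span is much larger than the rank the bound of \cite{TU} can be the better one. The
examples of that kind in \cite{TU} come from Pontrjagin classes, and Proposition \ref{P53}
improves the estimate given there for these classes as well.

Section \ref{sec-2} contains a quantitative form of Sard's theorem and Section \ref{sec-3} two
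lemmas on vector fields. The results above are proved in Section \ref{sec-4}. Section
\ref{sec-5} is concerned with examples and characteristic classes, and Section \ref{sec-6} with
manifolds of small rank.

We use \cite{BCR,DR} for semialgebraic geometry and \cite{MS} for characteristic classes.

\section{Preliminary results}\label{sec-2}

The lemma of this section is a variant of Yomdin's quantitative Sard theorem \cite{YO}. The
method of proof, Taylor approximation on small cubes followed by a semialgebraic estimate, is
his. We need two standard facts.

\begin{enumerate}[label={\rm(S\arabic*)}]
\item A continuous semialgebraic function $f(y,\la)$ on $Y\times[1,\infty)$, with $Y$ compact
and semialgebraic, is $O(\la^\kappa)$ uniformly in $y$ for some $\kappa>0$ \cite[\S2.6]{BCR}.
\item Let $(\Sigma_\pi)$ be a semialgebraic family of subsets of $\RR\times\RR^j$. There is an
integer $N$, independent of $\pi$, with the following property. Up to a finite set, the
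projection of $\Sigma_\pi$ on $\RR$ is a union of at most $N$ open intervals, over each of which
$\Sigma_\pi$ contains the graph of a $C^1$ map with monotone components. This is definable
choice combined with $C^1$ cell decomposition \cite[Chapters 3, 6 and 7]{DR}.
\end{enumerate}

Let $P$ be a Riemannian manifold of dimension $p\ge1$. Let $\Q$ be a Euclidean space, with
orthonormal coordinates $q_j$ and closed unit ball $\B$, and set $\RR^+=(0,\infty)$. A map $G$
from $P\times\Q\times\RR^+$ to a Euclidean space is {\em admissible} if
$$G(z,q,\la)=\Gamma(J(z),q,\la),$$
where $J\colon P\to\RR^r$ is smooth and the components of $\Gamma$ are quotients of polynomials
whose denominators have no zero on $\RR^r\times\Q\times\RR^+$.

The admissible functions form an algebra, which contains $C^\infty(P)$, the $q_j$ and
$\la^{\pm1}$. It is stable under vector fields of $P$ and under the $\partial/\partial q_j$. If
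it contains $f_1,\dots,f_l$, it contains $(1+f_1^2+\dots+f_l^2)^{-1}$.

We write $dG(\dot z,\dot q,\dot\la)$ for the differential of $G$, and omit $\dot\la$ when it is
zero. At a point $(z,q,\la)$, and for $\dot q\in\Q$, let $u_G(\dot q)\in T_zP$ be the unique
vector $\dot z$ that minimises
$$|\dot z|^2+|dG(\dot z,\dot q)|^2,$$
and let $\rho_G(\dot q)$ be the square root of the minimum. The vector $u_G(\dot q)$ is linear
in $\dot q$ and depends smoothly on the point.

\begin{lemma}\label{L21}
Let $G$ be admissible. Almost every $q\in\B$ has the following property. Given a compact set
$K\subset P$ and $R>0$, if $\la$ is a sufficiently large power of $2$, then
\begin{equation}\label{e21}
\rho_G(\dot q)\le\la^{1/2}|\dot q|\qquad\text{for all }\dot q\in\Q
\end{equation}
at every point $(z,q,\la)$ with $z\in K$ and $|G(z,q,\la)|\le R$.
\end{lemma}

\begin{proof}
Countably many pairs $(K,R)$ suffice, so we may fix $R$ and take for $K$ a closed cube in a
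chart. Let $E_\la$ be the set of $q\in\B$ for which \eqref{e21} fails at some $z\in K$ with
$|G|\le R$. By the Borel--Cantelli lemma it is enough to show that $E_\la$ has outer measure
$O(\la^{-1/4})$. Constants below do not depend on $\la$.

Suppose that \eqref{e21} fails at $(z,q,\la)$ for a unit vector $\dot q$. Set $u=u_G(\dot q)$,
$\beta=dG(u,\dot q)$ and $\rho=\rho_G(\dot q)$. Minimality means that
$\langle\beta,\partial_zG\,\dot z\rangle=-\langle u,\dot z\rangle$ for every $\dot z$. Hence
$$\langle\beta,\partial_qG\,\dot q\rangle=|\beta|^2+|u|^2=\rho^2.$$
Since $\rho>\la^{1/2}$, the vector $b=\beta/\rho$ satisfies, in the chart and for some index $j$,
\begin{equation}\label{e22}
|b|\le1,\qquad|\langle b,\partial_zG\rangle|\le C,\qquad
|\langle b,\partial_{q_j}G\rangle|\ge\la^{1/2}/C.
\end{equation}

Cut $K$ into $O(\la^{1/4})$ cubes of side $O(\la^{-1/(4p)})$. On each of them let $\tilde J$ be
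the Taylor polynomial of $J$ of degree $\nu$ at the centre, and set
$\tilde G=\Gamma(\tilde J,q,\la)$. The $C^1$ distance from $\tilde J$ to $J$ is
$O(\la^{-\nu/(4p)})$. By (S1), the derivatives of $\Gamma$ of order $\le2$ are $O(\la^\kappa)$
when its first argument is bounded and $q\in\B$. Fix $\nu>4p\kappa$. Then, for large $\la$, the
maps $\tilde G$ and $G$ are at $C^1$ distance $\le1$ as functions of $(z,q)$. So at our point
$|\tilde G|\le R+1$, and \eqref{e22} holds for $\tilde G$ with a larger $C$.

Fix a small cube, the index $j$, and the coordinates of $q$ other than $t=q_j$. Consider the
triples $(t,z,\tilde G(z,q,\la))$ such that $z$ is in the cube, $q\in\B$, $|\tilde G|\le R+1$,
and $\tilde G$ satisfies \eqref{e22} for some $b$. They form a member of a single semialgebraic
family. Its parameters are $\la$, the cube, the coefficients of $\tilde J$ and the fixed
coordinates of $q$. Apply (S2), and let $t\mapsto(z(t),g(t))$ be the map obtained over one of the
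intervals. Then $g'=\partial_z\tilde G\,z'+\partial_{q_j}\tilde G$, so \eqref{e22} gives
$$\la^{1/2}/C\le|g'(t)|+C|z'(t)|.$$
The components of $g$ and $z$ are monotone and bounded, so the integral of the right-hand side
is bounded. The interval therefore has length $O(\la^{-1/2})$.

By Fubini's theorem, the part of $E_\la$ coming from one cube and one index lies in a
semialgebraic set of measure $O(\la^{-1/2})$. Summing over cubes and indices gives
$O(\la^{-1/4})$.
\end{proof}

All large values of $\la$ can be used if $\la$ is allowed to move too.

\begin{corollary}\label{C22}
Let $G$ be admissible. Almost every $q\in\B$ has the following property. Given a compact set
$K\subset P$ and $R>0$, if $\la$ is a sufficiently large real number, then at every point
$(z,q,\la)$ with $z\in K$ and $|G|\le R$ there is a linear map
$\dot q\mapsto(\dot z,\dot\la)\in T_zP\times\RR$ such that
$$|dG(\dot z,\dot q,\dot\la)|\le\la^{1/2}|\dot q|.$$
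\end{corollary}

\begin{proof}
Apply Lemma \ref{L21} to the admissible map $G(z,q,(1+\tau^2)\la')$, with the manifold
$P\times\RR$ and the compact set $K\times[0,1]$. Every large $\la$ equals $(1+\tau^2)\la'$ with
$\tau\in[0,1]$ and $\la'$ a power of $2$. Take $\dot\la=2\tau\la'\dot\tau$.
\end{proof}

\section{Two lemmas on vector fields}\label{sec-3}

For a germ of curve $w(t)$ in a Euclidean space, set $\|w\|_j=\max_{0\le i\le j}|w^{(i)}(0)|$.

Let $a\mapsto D_a$ be a linear map from $\RR^s$ to the vector fields of a manifold $Z$. A
{\em control} is a polynomial curve $a(t)$ in $\RR^s$. Its {\em trajectory} from $z$ is the
germ of solution of $z'(t)=D_{a(t)}(z(t))$ with $z(0)=z$. The $j$-jet of the trajectory at $0$
depends only on $z$ and on the $(j-1)$-jet of the control.

Starting from a smooth map $G_0\colon Z\to\RR^{A_0}$, define maps $G_l\colon Z\to\RR^{A_l}$ by
induction. Let
$$T_l(z)\colon\RR^s\to\RR^s\times\RR^{A_l},\qquad T_l(z)a=(a,D_aG_l(z)).$$
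Let $\Pi_l(z)$ be the orthogonal projection onto the image of $T_l(z)$, and set
$$G_{l+1}=(G_l,\Pi_l).$$
Matrices carry the Hilbert--Schmidt norm, so $|\Pi_l|=\sqrt s$. This is the classical iteration
of the Gauss map (Nash blow-up, Semple tower; see \cite{MZ}). It is useful here because one
derivative of the bounded map $G_{L-1}$ controls $L$ derivatives of $G_0$ along a suitable curve.

\begin{lemma}\label{L31}
Given $L\ge1$, there is a constant $R$, depending only on $L$ and $s$, with the following
property. Suppose that $|D_{a_0}G_{L-1}(z)|\le1$ for a unit vector $a_0$. Then there are an
index $i$ and a control $a(t)$ of degree $<L$ with $a_i(t)\equiv1$ whose trajectory from $z$
satisfies
$$\|a\|_{L-1}\le R,\qquad\|(G_0\circ z)'\|_{L-1}\le R.$$
\end{lemma}

\begin{proof}
For a control $a(t)$ with trajectory $z(t)$, set
$$w_l(t)=T_l(z(t))a(t)=\bigl(a(t),(G_l\circ z)'(t)\bigr).$$
We claim that for $j=0,\dots,L-1$ there is a control with $a(0)=a_0$ and
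$\|w_{L-1-j}\|_j\le C_j$, where $C_0=2$ and $C_j=2^jC_{j-1}^2$.

For $j=0$ take the constant control. Let $j\ge1$ and $l=L-1-j$, and suppose that
$\|w_{l+1}\|_{j-1}\le C_{j-1}$. Write $\Pi(t)=\Pi_l(z(t))$. As $w_{l+1}=(w_l,\Pi')$, we have
\begin{equation}\label{e31}
\|w_l\|_{j-1}\le C_{j-1},\qquad\|\Pi'\|_{j-1}\le C_{j-1}.
\end{equation}
Add $bt^j/j!$ to the control, where $b\in\RR^s$. The $j$-jet of $z(t)$ does not change, so
\eqref{e31} still holds, while $w_l^{(j)}(0)$ increases by $T_l(z)b$. We can therefore choose
$b$ so that $\Pi(0)w_l^{(j)}(0)=0$. Differentiating the identity $w_l=\Pi w_l$ gives
$$w_l^{(j)}(0)=\sum_{h=1}^j\binom jh\Pi^{(h)}(0)\,w_l^{(j-h)}(0),$$
which has norm at most $2^jC_{j-1}^2$. This proves the claim.

Take the control with $\|w_0\|_{L-1}\le C_{L-1}$, and choose $i$ with $|a_i(0)|\ge s^{-1/2}$.
Use $\int_0^ta_i$ as a new parameter. The first $L$ derivatives at $0$ of this change of
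parameter, and of its inverse, are bounded in terms of $L$ and $s$. The reparametrised curve
solves the same system with $a/a_i$ in place of $a$. Finally, replace $a/a_i$ by its Taylor
polynomial of degree $L-1$ in the new parameter.
\end{proof}

The second lemma is the usual formula for the variation of a path in an orbit.

\begin{lemma}\label{L32}
Consider an infinitesimal action of a finite-dimensional Lie algebra $V$ on $M$, and a point
$x\in M$. Let $v(t)$, $\dot v(t)$ and $y(t)$ be curves in $V$ such that
$$y(0)=0,\qquad\dot v=y'+[v,y]+O(t^L).$$
Let $x_\varepsilon(t)$ solve $x_\varepsilon'=X_{v(t)+\varepsilon\dot v(t)}(x_\varepsilon)$ with
$x_\varepsilon(0)=x$. Then
$$\frac{\partial x_\varepsilon(t)}{\partial\varepsilon}\Big|_{\varepsilon=0}
=X_{y(t)}(x_0(t))+O(t^{L+1}).$$
\end{lemma}

\begin{proof}
In a chart, the left-hand side solves $\eta'=dX_v(\eta)+X_{\dot v}$ with $\eta(0)=0$. Since
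$dX_y(X_v)-dX_v(X_y)=X_{[v,y]}$, the curve $X_{y(t)}(x_0(t))$ solves
$\eta'=dX_v(\eta)+X_{y'+[v,y]}$, also with $\eta(0)=0$. Subtract the two equations.
\end{proof}

\section{Proof of Theorems \ref{T11} and \ref{T12}}\label{sec-4}

Assume the hypotheses of Theorem \ref{T12}. Set $m=\dim M$ and
$$L=m+2.$$
Embed $M$ in a Euclidean space $\RR^A$ and give it the induced metric.

In \cite{MT,TU} one chooses a generic subspace of $V$. Here we choose a large generic subspace
that varies polynomially with $s$ time variables. We build a bounded map $G$ that changes
quickly when a point follows the corresponding fundamental fields. Lemma \ref{L21} then
provides other vector fields along which $G$ changes slowly. The differences between the two
families are linearly independent.

\subsection{A family of vector fields}\label{sec-41}

Write $V=V_1\oplus\dots\oplus V_c$, where $V_j\oplus\dots\oplus V_c$ is the $j$-th term of the
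lower central series. Choose a Euclidean norm for which this sum is orthogonal. Let
$\delta_\la\colon V\to V$ be multiplication by $\la^{jL}$ on $V_j$. Since
$[V_j,V]\subset V_{j+1}\oplus\dots\oplus V_c$, for $\la\ge1$ and $w,y\in V$ we have
\begin{equation}\label{e41}
|\delta_\la^{-1}y|\le\la^{-L}|y|,\qquad
|\delta_\la^{-1}[\delta_\la w,y]|\le C\la^{-L}|w|\,|y|.
\end{equation}
This is the only place where nilpotency is used. In the abelian case, $\delta_\la$ is just
multiplication by $\la^L$.

Let $\Q$ be the space of polynomial maps $q\colon\RR^s\to\operatorname{Hom}(\RR^s,V)$ of degree
$<L$, with a Euclidean norm. Denote by $\partial_aq\in\Q$ the derivative of $q$ in the direction
$a\in\RR^s$. Define $F\colon\RR^s\to V$ by $Fa=\sum a_iv_i$. For $\la>0$ set
$$\omega=\la^{cL+1}F+\delta_\la\circ q(0),\qquad
D_a(x,q)=\bigl(X_{\omega a}(x),\ \la^{-1}\partial_aq\bigr).$$
For each $\la$, the $D_a$ are vector fields on $Z=M\times\Q$ that depend linearly on $a$.

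Apply the construction of Section \ref{sec-3} to $G_0(x,q)=x\in\RR^A$, and set
$$G(x,q,\la)=G_{L-1}(x,q).$$
If $x$ stays in a compact set, $G$ is bounded independently of $q$ and $\la$.

Moreover, $G$ is admissible with $P=M$. Indeed, each $D_a$ preserves admissible functions, and
$\Pi_l=T_l(T_l^{\top}T_l)^{-1}T_l^{\top}$. By the Cauchy--Binet formula, $\det(T_l^{\top}T_l)$ is
$1$ plus a sum of squares of minors of $T_l$. So $G_{l+1}$ is admissible if $G_l$ is.

\subsection{Absence of slow directions}\label{sec-42}

\begin{proposition}\label{P41}
Almost every $q\in\B$ has the following property. Given a compact set $K\subset M$, if $\la$ is
a sufficiently large real number, then
$$|D_aG(x,q,\la)|>|a|\qquad\text{for all }x\in K\text{ and all }a\in\RR^s-\{0\}.$$
\end{proposition}

\begin{proof}
For $i=1,\dots,s$ let $\mathcal A_i$ be the affine space of controls of degree $<L$ with
$a_i\equiv1$. It has dimension $(s-1)L$. For $a\in\mathcal A_i$ set $\xi(t)=\int_0^ta$, so that
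$\xi_i(t)=t$. The trajectory of $a$ from $(x,q)$ is $(x(t),q(\,\cdot+\xi(t)/\la))$, where
$x'(t)=X_{v(t)}(x(t))$ and
\begin{equation}\label{e42}
v(t)=\la^{cL+1}Fa(t)+\delta_\la w(t),\qquad w(t)=q(\xi(t)/\la)\,a(t).
\end{equation}
Set
$$H(x,a,q,\la)=\bigl(x'(0),\dots,x^{(L)}(0)\bigr)\in(\RR^A)^L.$$
This is a polynomial in $q$, $\la^{\pm1}$, the coefficients of $a$, and the values at $x$ of
iterated derivatives of $G_0$ along fundamental fields. So $H$ is admissible, with
$P=M\times\mathcal A_i$.

Let $q$ satisfy the conclusion of Corollary \ref{C22} for each of the $s$ maps $H$. Suppose that
the proposition fails for $q$ and $K$. By Lemma \ref{L31}, for arbitrarily large $\la$ there are
$i$, $x\in K$ and $a\in\mathcal A_i$ with
\begin{equation}\label{e43}
\|a\|_{L-1}\le R,\qquad|H(x,a,q,\la)|\le LR.
\end{equation}
From now on $C$ denotes constants independent of $\la$, $x$ and $a$.

Since $K$ is compact and $\dim V(\cdot)\ge s$, there is an $s$-dimensional subspace
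$V'\subset V$, depending on $x$, on which $|y|\le C|X_y(x)|$. Let $\mathcal Y$ be the space of
polynomials
$$y(t)=y_1t+\dots+y_Lt^L,\qquad y_j\in V'.$$
It has dimension $sL$. For $y\in\mathcal Y$, let $r(t)$ be the Taylor polynomial of degree $L-1$
at $0$ of $\delta_\la^{-1}(y'+[v,y])$. As $F$ takes central values, $[v,y]=[\delta_\la w,y]$. By
\eqref{e42} and \eqref{e43}, $\|w\|_{L-1}\le C$. Hence \eqref{e41} gives
$\|r\|_{L-1}\le C\la^{-L}\|y\|_L$.

Define $\dot q_y\in\Q$ by
$$\dot q_y(\zeta)\,b=b_i\,r(\la\zeta_i),\qquad\zeta,b\in\RR^s.$$
It depends linearly on $y$. Since $r$ has degree $\le L-1$,
\begin{equation}\label{e44}
|\dot q_y|\le C\la^{-1}\|y\|_L.
\end{equation}

Because $a_i=1$ and $\xi_i=t$, replacing $q$ by $q+\varepsilon\dot q_y$ adds
$\varepsilon\delta_\la r(t)$ to $v(t)$. By Lemma \ref{L32}, $\partial_qH\,\dot q_y$ is the list of
derivatives of orders $1,\dots,L$ at $0$ of the curve $X_{y(t)}(x(t))$ in $\RR^A$. The $j$-th
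of these equals $j!\,X_{y_j}(x)$ plus a linear expression in $y_1,\dots,y_{j-1}$. The
coefficients of this expression are bounded, by \eqref{e43}. Solving this triangular system
gives
\begin{equation}\label{e45}
\|y\|_L\le C\,|\partial_qH\,\dot q_y|.
\end{equation}

By \eqref{e43}, Corollary \ref{C22} applies at $(x,a,q,\la)$ when $\la$ is large. Compose the
linear map that it provides with $y\mapsto\dot q_y$. The result is a linear map from
$\mathcal Y$ to $T_{(x,a)}P\times\RR$, a space of dimension
$$m+(s-1)L+1=sL-1.$$
So some $y\ne0$ lies in its kernel, and for this $y$ we have
$|\partial_qH\,\dot q_y|\le\la^{1/2}|\dot q_y|$. With \eqref{e44} and \eqref{e45} this yields
$\|y\|_L\le C\la^{-1/2}\|y\|_L$, which is impossible for large $\la$.
\end{proof}

\subsection{End of the proofs}\label{sec-43}

Fix $q\in\B$ satisfying the conclusion of Proposition \ref{P41}, and those of Lemma \ref{L21}
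and Corollary \ref{C22} for $G$.

\begin{proof}[Proof of Theorem \ref{T12}]
Let $\la$ be a large power of $2$. Define vector fields $u_a$ on $M$, linear in $a\in\RR^s$, by
$$u_a(x)=u_G(\la^{-1}\partial_aq)\quad\text{at the point }(x,q,\la).$$
As $G$ is bounded over $K$, Lemma \ref{L21} shows that on $K$
$$\bigl(|u_a|^2+|dG(u_a,\la^{-1}\partial_aq)|^2\bigr)^{1/2}\le\la^{-1/2}|\partial_aq|\le|a|.$$
On the other hand, Proposition \ref{P41} says that
$|dG(X_{\omega a},\la^{-1}\partial_aq)|>|a|$ on $K$ for $a\ne0$. Therefore
$$Y_a=\la^{-cL-1}(X_{\omega a}-u_a)$$
has no zero on $K$ if $a\ne0$. In other words, $Y_{e_1},\dots,Y_{e_s}$ are linearly independent
on $K$, where $(e_i)$ is the standard basis of $\RR^s$. Finally,
$Y_{e_i}-X_{v_i}=O(\la^{-1})$ uniformly on $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T11}]
Let $s$ be the minimal dimension of the orbits; we may assume $s\ge1$. Up to sign, the
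fundamental fields define an infinitesimal action of the Lie algebra. Take $v_1=\dots=v_s=0$.

(a) Removing a collar shows that $M$ is diffeomorphic to a relatively compact open subset of
itself. By Theorem \ref{T12}, this subset has span $\ge s$.

(b) We may assume that $M$ is not compact. Cover $M$ by a locally finite family of compact
sets. Choose a smooth function $\la(x)$ so large on each of them that Proposition \ref{P41} and
Corollary \ref{C22} apply at every point $(x,q,\la(x))$, and that
$\la(x)^{-1/2}|\partial_aq|<|a|$ for $a\ne0$. All expressions below are evaluated at that point.

For each $x$, Corollary \ref{C22} gives a linear map
$a\mapsto(u_a,\ell_a)\in T_xM\times\RR$ such that
$$|dG(u_a,\la^{-1}\partial_aq,\ell_a)|<|a|\qquad(a\ne0).$$
This condition is open, and convex in the linear map. A partition of unity therefore gives such
maps depending smoothly on $x\in M$. By Proposition \ref{P41}, the map
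$a\mapsto(X_{\omega a}-u_a,\ell_a)$ is injective at every point. Hence
$TM\oplus\RR\cong E\oplus\RR^s$ for some vector bundle $E$.

The open manifold $M$ has the homotopy type of a complex of dimension $<m$, and over such a
complex stably isomorphic bundles of rank $m$ are isomorphic. Thus
$TM\cong E\oplus\RR^{s-1}$ and $\spn M\ge s-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C13}]
In (a) the span is $0$, by the Poincar\'e--Hopf theorem, so Theorem \ref{T11} applies.

Suppose that (b) fails. Then $\mathcal X$ has no common zero in the compact set $\overline U$.
So finitely many of its elements, $X$ among them, have no common zero on a neighbourhood of
$\overline U$. Apply Theorem \ref{T12} on this neighbourhood, with $s=1$. It shows that $X$ is a
uniform limit on $\overline U$ of fields without zeros, so its index in $U$ is zero.
\end{proof}

\section{Examples}\label{sec-5}

\begin{example}\label{E51}
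Let $1\le s\le m$ and let $\mathbb K$ be the Klein bottle. Set
$$M=\begin{cases}\RR P^{m-s}\times\TT^s&\text{if $m-s$ is even,}\\
\RR P^{m-s-1}\times\mathbb K\times\TT^{s-1}&\text{if $m-s$ is odd.}\end{cases}$$
In both cases $w_{m-s}(TM)\ne0$, so $\spn M\le s$. The translations of the torus, together with
a non-singular flow on $\mathbb K$ in the second case, give a locally free action of $\RR^s$.
Thus the span and the rank of $M$ both equal $s$, and the bound of Theorem \ref{T11}(a) is
attained. The bound of \cite{MT,TU} for these manifolds is $<(m+s)/2$.

Nilpotent cannot be weakened to solvable: the group of orientation-preserving affine maps of
the line acts smoothly on $S^2$ without fixed points (see \cite{TA}).
\end{example}

\begin{example}\label{E52}
Every action of $\RR^n$ on $S^{2r}$ or on $\CC P^r$ has a fixed point. The sphere $S^{4r+1}$ has
span $1$, so every action on it has an orbit of dimension $\le1$; the bound of \cite{MT} is $2r$.
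By Adams's theorem \cite{AD}, $\spn S^m\le2\log_2(m+1)+1$. So on spheres the minimal dimension
of the orbits grows at most logarithmically with $m$.
\end{example}

Turiel \cite[Proposition 5.7]{TU} shows that a non-zero element of degree $4\ell\ge4$ in the
real Pontrjagin ring forces an orbit of dimension $\le m-\ell-1$. Part (c) below always implies
this, and is stronger for $\ell\ge4$.

\begin{proposition}\label{P53}
Let $\RR^n$ act on a connected $m$-manifold $M$, not necessarily of finite type, and let $s$ be
the minimal dimension of the orbits.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $w_j(TM)\ne0$, then $s\le m-j$.
\item If the real Pontrjagin class $p_\ell(TM)$ is not zero, then $s\le m-2\ell$.
\item If the real Pontrjagin ring of $M$ is not zero in degree $4\ell\ge4$, then
$s\le m-4\ell/3$.
\end{enumerate}
\end{proposition}

\begin{proof}
A non-zero cohomology class with coefficients in a field is non-zero on some relatively compact
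open set. Over this set, Theorem \ref{T12} gives $TM\cong E\oplus\RR^s$ with $E$ of rank $m-s$.
This proves (a) and (b).

For (c) we run the arguments of Simen \cite[Proposition 4.2]{TU} and Bott \cite{BT} with complex
coefficients. Suppose that $3s>3m-4\ell$ and set $j=m-2\ell+1$, so that $1\le j\le s$. Let
$\Sigma_r$, $r\ge s$, be the union of the orbits of dimension $r$. By \cite[Lemma 4.1]{TU} and
its proof, $\Sigma_r$ is covered by countably many charts in which the isotropy subalgebra
$I(x)$, $x\in\Sigma_r$, is given by a smooth function of $m-r$ coordinates.

Consider the $j$-tuples $(f_1,\dots,f_j)$ of vectors of $\CC^n$ that are linearly dependent
modulo $I(x)\otimes\CC$. They form a finite union of submanifolds of real codimension at least
$2(r-j+1)$. This number exceeds $m-r$, since $3r>3m-4\ell$. By Sard's theorem there is therefore
a $j$-tuple such that the complex vector fields $X_{f_1},\dots,X_{f_j}$ are independent at every
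point. They span a subbundle $E$ of $TM\otimes\CC$ of corank $2\ell-1$.

Choose a connection on $TM\otimes\CC$ with $\nabla_{X_{f_i}}=[X_{f_i},\,\cdot\,]$ for all $i$.
As the $X_{f_i}$ commute, its curvature vanishes on $E\times E$. So the entries of the curvature
lie in the ideal generated by the annihilator of $E$, and any product of $2\ell$ of them is
zero. Thus the Pontrjagin ring vanishes in degree $4\ell$, a contradiction.
\end{proof}

\begin{example}\label{E54}
Let $M$ be $\CC P^7$ with a non-empty finite set removed. Then $p_3(TM)\ne0$, so every action of
$\RR^n$ on $M$ has an orbit of dimension $\le8$. The bound in \cite[Example 5.6]{TU} is $10$.
\end{example}

\section{$\RR^n$-actions on manifolds of small rank}\label{sec-6}

To restate Theorem \ref{T11} in terms of the rank, we use a direct consequence of the
classification of foliations on open manifolds.

\begin{lemma}\label{L61}
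Let $M$ be a connected open $m$-manifold of rank $k$ that has the homotopy type of a complex of
dimension $\le m-k+1$. Then $\spn M=k$. The condition on the homotopy type always holds if
$k\le2$.
\end{lemma}

\begin{proof}
Suppose that $TM\cong E\oplus\RR^{k+1}$, with $E$ of rank $e=m-k-1$. By Thurston \cite{TH}, the
homotopy fibre of $B\Gamma_e\to BGL_e(\RR)$ is $(e+1)$-connected. Since $M$ has homotopy
dimension $\le e+2$, the bundle $E$ is the normal bundle of a Haefliger structure. This structure
is represented by a foliation $\mathcal H$ of codimension $e$ on a neighbourhood $W$ of the zero
section of $E$, transverse to the fibres \cite{HA}.

The products of the leaves of $\mathcal H$ with points form a foliation of $W\times\RR^{k+1}$.
Its normal bundle along the zero section is isomorphic to $TM$. As $M$ is open, the
Gromov--Phillips theorem \cite{GR,PH} provides a map $(f,g)\colon M\to W\times\RR^{k+1}$
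transverse to this foliation. Then $f^*\mathcal H$ has leaves of dimension $k+1$, and $g$ is a
local diffeomorphism on each leaf. The coordinate fields of $\RR^{k+1}$ lift to $k+1$ commuting
independent fields tangent to the leaves. This contradicts the definition of $k$.
\end{proof}

\begin{corollary}\label{C62}
Let $\RR^n$ act on a connected $m$-manifold $M$ of finite type and rank $k$. Then some orbit has
dimension $\le k$ in each of the following cases:
\begin{enumerate}[label={\rm(\roman*)}]
\item $M$ is compact and $k=0$;
\item $M$ is open and $k\le2$;
\item $M$ is open and has the homotopy type of a complex of dimension $\le m-k+1$.
\end{enumerate}
In cases {\rm(ii)} and {\rm(iii)}, without the finite type hypothesis, some orbit has dimension
$\le k+1$.
\end{corollary}

\begin{proof}
In each case $\spn M=k$. Apply Theorem \ref{T11}.
\end{proof}

\begin{remark}\label{R63}
Two questions are left open. The fields given by Theorem \ref{T12} need not commute, and we do
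not know whether there is always an orbit of dimension at most the rank. By Theorem \ref{T11}, a
counterexample of finite type would have rank strictly smaller than its span. Nor do we know
whether the term $+1$ in Theorem \ref{T11}(b) is needed.
\end{remark}

\end{document}
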